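\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\AAA{{\mathcal A}}
\newcommand\BB{{\mathcal B}}
\newcommand\HH{{\mathcal H}}
\newcommand\JJ{{\mathcal J}}
\newcommand\LL{{\mathcal L}}
\newcommand\NN{{\mathcal N}}
\newcommand\PP{{\mathcal P}}
\newcommand\XX{{\mathcal X}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\pf{\noindent{\bf Proof:} }
\newcommand\epf{$\diamond$\medskip}

\begin{document}

\title[Moebius rigidity for manifolds close outside a horoball]{Moebius rigidity for negatively curved manifolds which are close outside a horoball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X,Y$ be complete simply connected manifolds of dimension $n\geq 3$, with sectional curvatures at most $-1$ and with bounded geometry. A Moebius homeomorphism $f:\partial X\to\partial Y$ has a defect, a function on $X$ which never exceeds $\frac12\log 2$ and vanishes identically exactly when $f$ extends to an isometry. We show that the defect vanishes as soon as it is less than a constant $\epsilon$ outside one horoball. The constant depends only on $n$ and on the bounds for the curvature and its derivatives.

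This gives Moebius rigidity for deformations of the metric which need be neither compactly supported nor decaying, and which may be large on a horoball. It also gives global Moebius rigidity when the curvature is nearly constant outside a compact set. In particular a negatively curved asymptotically hyperbolic metric on a ball is determined, among such metrics, by its renormalized boundary distance.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article is concerned with the question whether a complete simply connected negatively curved manifold is determined by the cross-ratio on its boundary at infinity, that is, whether every Moebius homeomorphism $f:\partial X\to\partial Y$ extends to an isometry. For equivariant maps between the boundaries of universal covers of closed manifolds, this is the marked length spectrum problem of Burns and Katok \cite{BK}; see \cite{O,B1}.

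\medskip

We recall what is known without a group action. Bourdon \cite{Bo} gave a positive answer when $X$ is a rank one symmetric space with maximal curvature $-1$ and $Y$ is CAT($-1$). Biswas \cite{B2} considered compactly supported deformations $g$ of a metric $g_0$, both with curvature at most $-1$. He proved rigidity for smooth $1$-parameter families, and for deformations which are $C^{2,\alpha}$-small and preserve volume. In later preprints he treats, in pinched curvature, all compactly supported deformations \cite{B4} and all surfaces \cite{B5}; these two preprints are not used here. The compactly supported case is closely related to boundary rigidity of a large ball, proved for $n\geq3$ by Stefanov, Uhlmann and Vasy \cite{SUV2}.

For deformations which are not compactly supported, the results in dimension $n\geq 3$ that we know of assume decay. The linearized problem for decaying tensors is solved in \cite{LRS}. For asymptotically hyperbolic metrics, rigidity is known along $1$-parameter families \cite{GGSU} and within a conformal class \cite{HM}, while the global statement is known for surfaces \cite{L}.

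\medskip

Given a sequence $\Lambda=(\Lambda_j)_{j\geq0}$, let $\HH(n,\Lambda)$ be the class of complete simply connected Riemannian $n$-manifolds with sectional curvatures at most $-1$ and $|\nabla^j\Rm|\leq\Lambda_j$ for all $j$. We define the {\it defect} of a Moebius homeomorphism $f:\partial X\to\partial Y$ by
$$
\delta(x)=\min_{y\in Y}\ \max_{\xi\in\partial X}\ |\log df_{\rho_x,\rho_y}(\xi)|,\qquad x\in X,
$$
where $df_{\rho_x,\rho_y}$ is the derivative of $f$ for the visual metrics based at $x$ and $y$. This is the distance from $f_*\rho_x$ to the set of visual metrics of $Y$ in the space of Moebius metrics introduced in \cite{B1}. It is shown there that $\delta\leq\frac12\log2$ always holds. The map $f$ extends to an isometry if and only if $\delta\equiv0$. Our main result is the following:

\begin{theorem}\label{main}
For every $n\geq3$ and $\Lambda$ there is an $\epsilon>0$ with the following property. Let $X,Y\in\HH(n,\Lambda)$ and let $f:\partial X\to\partial Y$ be a Moebius homeomorphism. If $\delta\leq\epsilon$ outside some horoball of $X$, then $f$ extends to an isometry $X\to Y$.
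\end{theorem}

Every compact set lies in a horoball, so it is enough that $\limsup_{x\to\infty}\delta(x)<\epsilon$. In the statements below $n\geq 3$, and $\epsilon'>0$ is a second constant depending only on $n$ and $\Lambda$. For bi-Lipschitz metrics $g_0,g$ we write $\hat{id}_{g_0,g}$ for the boundary map induced by the identity.

\begin{theorem}\label{deform}
Let $g_0,g$ be bi-Lipschitz equivalent metrics on $X$, both in $\HH(n,\Lambda)$, such that $|g-g_0|_{g_0}\leq\epsilon'$ outside some $g_0$-horoball. If $\hat{id}_{g_0,g}$ is Moebius, then it extends to an isometry.

If $(g_t)_{0\leq t\leq1}$ is a family of metrics in $\HH(n,\Lambda)$, continuous in the uniform norm, and all the maps $\hat{id}_{g_0,g_t}$ are Moebius, then they extend to diffeomorphisms $f_t$ with $f_t^*g_t=g_0$.
\end{theorem}

Thus in bounded geometry both theorems of \cite{B2} hold without any condition on supports or volumes, and no smallness is needed on a horoball. The next result assumes no closeness of the two metrics.

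\begin{theorem}\label{pinched}
Let $X,Y\in\HH(n,\Lambda)$ and $a\geq1$. Suppose that outside compact sets the sectional curvatures of $X$ and $Y$ lie in $[-(1+\epsilon')a^2,-a^2]$. Then every Moebius homeomorphism $\partial X\to\partial Y$ extends to an isometry.
\end{theorem}

Recall that a metric $g$ on the interior of a closed ball is {\it asymptotically hyperbolic} if, for a boundary defining function $\varrho$, the metric $\varrho^2g$ extends smoothly to the boundary and $|d\varrho|_{\varrho^2g}=1$ there. In negative curvature its {\it renormalized boundary distance} is the limit of $d(x,y)+\log\varrho(x)+\log\varrho(y)$ as $x,y$ tend to distinct boundary points \cite{GGSU}.

\begin{cor}\label{ah}
If two negatively curved asymptotically hyperbolic metrics on a ball of dimension $n\geq3$ have the same renormalized boundary distance, for some choices of defining functions, then they are isometric by a map which extends continuously to the identity of the boundary.
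\end{cor}

\begin{cor}\label{mls}
Let $g_0,g$ be metrics on a closed $n$-manifold with the same marked length spectrum, whose universal covers belong to $\HH(n,\Lambda)$. If $|g-g_0|_{g_0}\leq\epsilon'$, or if both metrics have sectional curvatures in $[-1-\epsilon',-1]$, then they are isometric.
\end{cor}

With a constant depending on the closed manifold, the first case follows from the theorem of Guillarmou and Lefeuvre \cite{GL}. Here the constant is independent of topology, volume, diameter and injectivity radius. The second case should be compared with Hamenst\"adt's theorem \cite{H}, in which one metric is exactly locally symmetric. Finally, the defect may be allowed to be large in infinitely many places:

\begin{theorem}\label{sparse}
Let $n,\Lambda,\epsilon$ be as in Theorem \ref{main}. For every $D>0$ there is an $R>0$ such that the conclusion of Theorem \ref{main} also holds whenever $\{\delta>\epsilon\}$ is covered by balls of radius $D$ whose centres are at mutual distance at least $R$.
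\end{theorem}

We do not settle the general question, which would amount to taking $\epsilon=\frac12\log2$ in Theorem \ref{main}. We also do not know whether the bounds on the curvature tensor and its derivatives, which are not assumed in \cite{B2}, can be dropped.

\medskip

The proof of Theorem \ref{main} has two main steps. In each we show, for suitable functions $\varphi$, that a bound $\delta\leq\varphi$ improves itself to $\delta\leq C\varphi^{3/2}$. This is possible because $\log df$ defines a function $u$ on the unit tangent bundle whose derivative along the geodesic flow is a symmetric $2$-tensor, up to a quadratic error. As in \cite{GL}, we play this error against a linear estimate and use interpolation to recover lost derivatives.

Let $b$ be the Busemann function of the horoball. The first step turns smallness into decay, $\delta\leq e^{-\lambda b}$ with $\lambda$ large. It rests on an estimate for bounded solutions of the transport equation, which we deduce from the Carleman estimate of Paternain and Salo \cite{PS} and a maximum principle. The second step turns decay into vanishing. It rests on an estimate for the ray transform with weight $e^{\lambda b}$, proved by the method of Uhlmann and Vasy \cite{UV,SUV1} with the scaling used by Vasy in \cite{V}. Its constants are polynomial in $\lambda$, so replacing $\lambda$ by $3\lambda/2$ moves the horosphere by only $O(\lambda^{-1}\log\lambda)$, and these displacements are summable.

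\medskip

Section 2 contains background material, and section 3 the linearization. The two steps occupy sections 4 and 5. The theorems are proved in section 6.

\section{Moebius maps, Busemann functions and the defect}

Throughout, $X,Y\in\HH(n,\Lambda)$ have metrics $g,g_Y$, and $f:\partial X\to\partial Y$ is a Moebius homeomorphism. We fix $\kappa=\kappa(n,\Lambda)$ such that all curvatures lie in $[-\kappa^2,-1]$. Constants $C,c>0$ depend only on $n$, $\Lambda$ and the parameters indicated. A function or tensor is called {\it tame} if it and each of its covariant derivatives are bounded by such constants.

The visual metrics $\rho_x(\xi,\eta)=e^{-(\xi|\eta)_x}$ satisfy, by Rauch comparison,
\begin{equation}\label{angle}
\rho_x(\xi,\eta)^\kappa\leq\sin\tfrac12\angle_x(\xi,\eta)\leq\rho_x(\xi,\eta).
\end{equation}
We identify $\partial Y$ with $\partial X$ by $f$, and put $u(x,y,\xi)=\log df_{\rho_x,\rho_y}(\xi)$. The geometric mean-value theorem and the formula for derivatives of visual metrics (see \cite[section 2]{B2}) give
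\begin{equation}\label{gmvt}
\rho_y(\xi,\eta)^2=e^{u(x,y,\xi)+u(x,y,\eta)}\rho_x(\xi,\eta)^2,\qquad u(x,y,\xi)=b_\xi(x)-b'_\xi(y),
\end{equation}
where $b_\xi,b'_\xi$ are suitably normalized Busemann functions of $X,Y$, decreasing towards $\xi$. We write $v_\xi=-\nabla b_\xi$ and $w_\xi=-\nabla b'_\xi$.

Choose for each $x$ a point $y(x)$ realizing the minimum $\delta(x)$. Since $d(x,x')=\max_\xi|b_\xi(x)-b_\xi(x')|$, and likewise in $Y$, such a point exists, $\delta$ is $1$-Lipschitz, and
\begin{equation}\label{qi}
|d(y(x),y(x'))-d(x,x')|\leq\delta(x)+\delta(x').
\end{equation}
If $\delta\equiv0$, then $x\mapsto y(x)$ preserves distances and Busemann functions. It therefore maps rays ending at $\xi$ onto rays ending at $\xi$, and is a surjective isometry extending $f$. We shall use the bound $\delta\leq1$ of \cite{B1} without further mention.

For $p\in X$ let $r_p=d(p,\cdot)$, and let $\JJ_p$ be the volume density in polar coordinates at $p$. Recall that $\JJ_p(x)=\JJ_x(p)$.

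\begin{lemma}\label{tame}
On $\{r_p\geq1\}$ the forms $dr_p$ and $d\log\JJ_p$ are tame, and $\nabla^2r_p\geq g-dr_p^2$. Every Busemann function $b$ is smooth, $db$ is tame, and $\nabla^2b\geq g-db^2$.
\end{lemma}

\pf Let $\nu=\nabla r_p$ and $S=\nabla\nu$. By Hessian comparison $1\leq S\leq C$ on $\nu^\perp$. We bound first $T=\nabla^jr_p$ for $j\geq3$, and then $T=\nabla^j\log\JJ_p$ for $j\geq1$, by induction on $j$. Differentiating $|\nabla r_p|^2=1$, respectively $\nu\log\JJ_p=\Delta r_p$, $j$ times and commuting derivatives gives
$$
\nabla_\nu T+\sum_{i=1}^jT(\cdot,\dots,S\,\cdot,\dots,\cdot)=O(1),
$$
with $S$ in the $i$-th slot. The component $T(\nu,\dots,\nu)$ equals $0$, respectively $\nu^{j-1}\Delta r_p$, and so is bounded. The part $T'$ of $T$ orthogonal to $dr_p^{\otimes j}$ satisfies $\nu|T'|\leq-|T'|+C$. It is bounded on $\{r_p=1\}$ by bounded geometry, hence on $\{r_p\geq 1\}$. Letting $p$ tend to infinity gives the assertions about $b$. \epf

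We shall also use the Gagliardo--Nirenberg inequality in the following form. Given $j$ and $0<\theta<1$, there is an $M$ such that for a tensor $T$ on a ball $B=B(z,s)$ of small radius $s$ in $\R$, in $X$, or in the unit tangent bundle $SX$,
\begin{equation}\label{interp}
s^j|\nabla^jT(z)|\leq C\Big(\frac1{\operatorname{vol}B}\int_B|T|^2\Big)^{(1-\theta)/2}\,\|T\|_{C^M(B)}^\theta .
\end{equation}

\section{Linearization of the Moebius condition}

\begin{lemma}\label{map}
There is a smooth map $F:X\to Y$ with $dF$ tame such that $|u(x,F(x),\xi)|\leq C\delta(x)$ for all $x,\xi$.
\end{lemma}

\pf Let $s$ be a small constant and $\{x_i\}$ a maximal $s$-separated set. Let $\{\chi_i\}$ be a tame partition of unity subordinate to the balls $B_i=B(x_i,2s)$, and put $y_i=y(x_i)$. We first define $F_i:B_i\to Y$ with $dF_i$ tame and $d(F_i(x),y(x))\leq C\delta(x)$.

If $\delta(x_i)\geq4s$, then $\delta\geq2s$ on $B_i$, and by \eqref{qi} we may take $F_i\equiv y_i$. Otherwise choose $\xi_1,\dots,\xi_n$ such that the $w_{\xi_k}$ are orthonormal at $y_i$, and put $\Phi=(b_{\xi_k})_k$, $\Phi'=(b'_{\xi_k})_k$. By Lemma \ref{tame}, $\Phi'$ is a chart on a ball of fixed radius about $y_i$, with uniform bounds on its derivatives and those of its inverse. For $x\in B_i$ we have $\delta(x)\leq6s$, $d(y(x),y_i)\leq12s$ and $|\Phi(x)-\Phi'(y(x))|\leq\sqrt n\,\delta(x)$. So for $s$ small we may take $F_i=\Phi'^{-1}\circ\Phi$.

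Let $F(x)$ be the point minimizing $\sum_i\chi_i(x)d(\cdot,F_i(x))^2$. Since balls are convex, $d(F(x),y(x))\leq C\delta(x)$. The function minimized has Hessian at least $2$, so $dF$ is tame by the implicit function theorem. \epf

The functions $u_\xi(x)=u(x,F(x),\xi)$ are tame, with gradient $dF^*w_\xi-v_\xi$. We define a function $u$ on $SX$, a tame symmetric $2$-tensor $h$, and a bounded function $\mu$ by
$$
u(x,v_\xi)=u_\xi(x),\qquad h=\tfrac12(F^*g_Y-g),\qquad\mu(x)=\max_\xi|\nabla u_\xi(x)|.
$$
Symmetric tensors are regarded as functions of a tangent vector, $h(v)=h(v,v)$, and $\XX$ denotes the geodesic vector field.

\begin{lemma}\label{lin} We have the following:

\noindent(1) $|h|\leq C\mu$ and $|\XX u-h|\leq C\mu^2$.

\noindent(2) $|u(x,v)+u(x,-v)|\leq C\mu(x)^2$.

\noindent(3) $\delta(x)\leq\max_v|u(x,v)-\omega(v)|+C(\mu(x)+\delta(x))^2$ for every $\omega\in T^*_xX$.

\noindent(4) $u$ is uniformly H\"older continuous on $SX$, with exponent $1/\kappa$.
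\end{lemma}

\pf (1) Write $v=v_\xi$ and $w=w_\xi$. We have $|dF^*w-v|\leq\mu$, and $w$ runs over the whole unit sphere at $F(x)$. Hence the singular values of $dF$ are within $\mu$ of $1$. This bounds $h$, and gives
$$
|dF\,v-w|\leq|dF(v-dF^*w)|+|(dF\,dF^*-1)w|\leq C\mu.
$$
Since $\xi$ is constant along the flow, $\XX u=\langle dF\,v,w\rangle-1=h(v)-\frac12|dF\,v-w|^2$.

(2) If $v_\eta=-v_\xi$ at $x$, then $|w_\xi+w_\eta|\leq C\mu$, so $1-C\mu^2\leq\rho_{F(x)}(\xi,\eta)^2\leq1$ by \eqref{angle}. For small $\mu$ the claim follows from \eqref{gmvt}. Otherwise it follows from the boundedness of $u$.

(3) We may assume $\max|u-\omega|\leq\max|u|$ on the fibre at $x$, so that $|\omega|\leq C\delta(x)$. Let $V$ be the vector dual to $\omega$ and $y=\exp_{F(x)}(-dF\,V)$. Taylor's formula for $b'_\xi$ gives
$$
u(x,y,\xi)=u(x,v)-\langle w,dF\,V\rangle+O(|V|^2)=u(x,v)-\omega(v)+O(\mu|V|+|V|^2).
$$

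(4) By \eqref{gmvt} the metrics $\rho_x$ and $\rho_{F(x)}$ are uniformly bi-Lipschitz. Apply \eqref{gmvt} to $(\xi,\eta)$ and $(\xi',\eta)$, with $\eta$ opposite to $\xi$ at $x$. The triangle inequality gives $|u_\xi(x)-u_{\xi'}(x)|\leq C\rho_x(\xi,\xi')\leq C\angle_x(\xi,\xi')^{1/\kappa}$. Finally, $u_\xi$ and $v_\xi$ are uniformly Lipschitz in $x$. \epf

Suppose now that $\delta\leq\varphi$, where $\log\varphi$ is $\lambda$-Lipschitz and $\lambda\geq1$. Applying \eqref{interp} to $u_\xi$ on balls of radius $c/\lambda$, we obtain for each $0<\theta<1$
\begin{equation}\label{mu}
\mu\leq C_\theta\,\lambda\,\varphi^{1-\theta}.
\end{equation}
The function $u$ is smooth along weak stable leaves. By Lemma \ref{lin}(2) it is also smooth along weak unstable leaves up to a quadratic error. We deduce that it is smooth up to an almost quadratic error, adapting the Fourier transform argument of Hurder and Katok \cite{HK}.

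\begin{prop}\label{smooth}
With $\varphi$ as above, for all $M$ and $0<\theta<1$ there is a smooth function $U$ on $SX$ with $\|U\|_{C^M}\leq C$ and $|U-u|\leq C\varphi^{2-\theta}$, where $C=C(\lambda,M,\theta)$.
\end{prop}

\pf Cover $SX$ by uniform charts $z$ of a small fixed radius with bounded overlap. It suffices to approximate $\chi u$, where $\chi$ is a member of a tame partition of unity subordinate to this cover. Let $\check u(x,v)=u(x,-v)$. A constant covector $\zeta$ of the chart has at each point $(x,v)$ a component $\zeta_0$ along the flow, and horizontal and vertical components $\zeta_H,\zeta_V\in v^\perp$. Let $Q(\zeta)$ be the value of $\langle\zeta_H,\zeta_V\rangle$ at the centre $(x_0,v_0)$ of the chart. We claim that for a small $c>0$ and all $N$,
\begin{equation}\label{cones}
|\widehat{\chi u}(\zeta)|\leq C_N|\zeta|^{-N}\ \text{ if }Q(\zeta)\leq c|\zeta|^2,\qquad
|\widehat{\chi\check u}(\zeta)|\leq C_N|\zeta|^{-N}\ \text{ if }Q(\zeta)\geq-c|\zeta|^2.
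\end{equation}
The flip $v\mapsto-v$ changes the sign of $Q$, so it is enough to prove the first bound.

We absorb the Liouville density into $\chi$. Take $k\in C_c^\infty(0,1)$ with integral $1$, and let $T$ be large. With $v_p=-\nabla r_p$, the substitution $p=\exp_x(tv)$ gives
$$
\widehat{\chi u}(\zeta)=\int_X\int_X(\chi ue^{-i\zeta\cdot z})(x,v_p(x))\,\frac{k(r_p(x)-T)}{\JJ_p(x)}\,dx\,dp.
$$
Let $\xi_p$ be the endpoint of the ray from $x_0$ through $p$. As $T\to\infty$ we have $v_p-v_{\xi_p}\to0$ uniformly near $x_0$. By Lemma \ref{lin}(4) we may therefore replace $u(x,v_p(x))$ by the tame function $u_{\xi_p}(x)$, with a total error $o(1)$.

The phase $x\mapsto\zeta\cdot z(x,v_p(x))$ has gradient $\zeta_0v_p+\zeta_H-S\zeta_V$, where $S=\nabla^2r_p$. If the chart is small, then $\langle\zeta_H,\zeta_V\rangle\leq2c|\zeta|^2$ throughout it. At a point where the gradient had norm at most $c|\zeta|$, we would have $|\zeta|\leq C|\zeta_V|$ and
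$$
|\zeta_V|^2\leq\langle S\zeta_V,\zeta_V\rangle\leq\langle\zeta_H,\zeta_V\rangle+c|\zeta||\zeta_V|\leq Cc|\zeta|^2.
$$
This is impossible for small $c$. We may thus integrate by parts $N$ times in $x$. By Lemma \ref{tame} the inner integral is at most $C_N|\zeta|^{-N}\int\JJ_p^{-1}dx$, the integral being over $B(x_0,1)\cap\{T\leq r_p\leq T+1\}$. Integrating in $p$ and letting $T\to\infty$ proves \eqref{cones}.

Put $q=\min(\varphi(x_0),\frac12)^{2-\theta/2}$. By \eqref{mu} and Lemma \ref{lin}(2), $|u+\check u|\leq Cq$ on the chart. Let $P_j$, $j\geq 0$, be Littlewood--Paley projections. Write $1=A_-+A_+$, where $A_\mp$ are Fourier multipliers, smooth and homogeneous of degree $0$, supported in the first and second cone of \eqref{cones} respectively. For $j\geq1$,
$$
P_j(\chi u)=P_jA_-(\chi u)-P_jA_+(\chi\check u)+P_jA_+(\chi(u+\check u)).
$$
Hence $\|P_j(\chi u)\|_\infty\leq C(2^{-j(M+1)}+q)$. Also $\|P_j(\chi u)\|_\infty\leq C2^{-j/\kappa}$ by Lemma \ref{lin}(4). The sum of the terms with $2^{-j(M+1)}\geq q$ is bounded in $C^M$, and the sum of the others is $O(q\log(1/q))$. Multiplying the first sum by a cutoff equal to $1$ on the support of $\chi$ gives the required approximation. \epf

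\section{Bounded solutions of the transport equation}

We write $U=\sum_{l\geq0}U_l$ for the decomposition of a function on $SX$ into spherical harmonics in the fibres, and identify $U_l$ with a trace-free symmetric $l$-tensor. Then $\XX=\XX_++\XX_-$, where $\XX_\pm$ changes the degree by $\pm1$ and $\XX_+T$ is the trace-free part of the symmetrized derivative of $T$. We shall use the following case of \cite[Theorem 1.1]{PS}, obtained by applying that theorem to a large ball.

\begin{theorem}[Paternain--Salo]\label{carleman}
For $\tau\geq1$, $m\geq1$ and $W\in C_c^\infty(SX)$,
$$
\sum_{l\geq m}l^{2\tau}\|W_l\|^2_{L^2}\leq\frac{C_n}\tau\sum_{l\geq m+1}l^{2\tau}\|(\XX W)_l\|_{L^2}^2,
$$
where $C_n$ depends only on $n$.
\end{theorem}

Call $\varphi=e^{-G}$ {\it $\lambda$-admissible} if $G$ is smooth and bounded above, $|\nabla G|\leq\lambda$, and $\nabla^2G\geq-\frac14g$. Given $x_0\in X$ we put $r=(1+r_{x_0}^2)^{1/2}$, so that $dr$ is tame.

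Closed negatively curved manifolds carry no nonzero trace-free conformal Killing tensors of positive degree \cite{DS}. We need a quantitative version of this for bounded tensors on $X$.

\begin{lemma}\label{ckt}
Let $\varphi$ be $\lambda$-admissible and let $T$ be a smooth bounded trace-free symmetric $l$-tensor, $l\geq1$. If $|\XX_+T|+|\nabla\XX_+T|\leq\varphi$, then $|T|\leq C(\lambda,l)\varphi$.
\end{lemma}

\pf On the bundle of orthonormal frames $(e_1,\dots,e_n)$, let $H_1,H_2$ be the horizontal lifts of $e_1,e_2$. Put
$$
\nu=e_1+ie_2,\qquad Z=H_1+iH_2,\qquad\LL=H_1^2+H_2^2,\qquad t=T(\nu,\dots,\nu).
$$
A homogeneous harmonic polynomial which vanishes on the null cone is zero, so $|T|\leq C\max|t|$ on each fibre. Since $\nu$ is null, $s:=Zt$ equals $(\XX_+T)(\nu,\dots,\nu)$. Hence $|s|+|\bar Zs|\leq C\varphi$.

Suppose $T\neq0$. For small $\sigma>0$ the function $\log|t|+G-\sigma r$ attains its maximum, and we compute at such a point. Rotating $e_1$, and then $e_2$, towards a vector $e\perp e_1,e_2$ shows that $T(e,\nu,\dots,\nu)=0$. Let $K\leq-1$ be the curvature of the plane spanned by $e_1,e_2$. Modulo vectors orthogonal to this plane, $\Rm(\nu,\bar\nu)\nu=-2i\Rm(e_1,e_2)\nu=2K\nu$. The Ricci identity therefore gives
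$$
[Z,\bar Z]t=-l\,T(\Rm(\nu,\bar\nu)\nu,\nu,\dots,\nu)=-2lKt.
$$
As $\LL=\bar ZZ+\frac12[Z,\bar Z]$, it follows that
$$
\LL\log|t|=-lK+\operatorname{Re}\Big(\frac{\bar Zs}t-\frac{s\,\bar Zt}{t^2}\Big).
$$
The first order condition reads $s/t+\overline{\bar Zt/t}=-2Z(G-\sigma r)$, so $|\bar Zt/t|\leq|s/t|+C$. With $q=\varphi/|t|$, the second order condition now yields
$$
0\geq l-\tfrac12-C\sigma-Cq-Cq^2.
$$
Thus $q\geq c$ at the maximum, and $|t|e^{G-\sigma r}\leq C$ everywhere. Let $\sigma\to0$. \epf

\begin{theorem}\label{liouville}
Given $\lambda$ and $0<\theta<1$, there is an $M$ with the following property. Let $\varphi$ be $\lambda$-admissible, $U$ a smooth function on $SX$ and $h$ a smooth symmetric $2$-tensor. If $\|U\|_{C^M}+\|h\|_{C^M}\leq A$ and $|\XX U-h|\leq A\varphi$, then
$$
|U-U_0-U_1|\leq C(\lambda,\theta,A)\,\varphi^{1-\theta}.
$$
\end{theorem}

\pf Call $T$ {\it small} if, for all $j$ and $0<\theta'<1$, we have $|\nabla^jT|\leq C\varphi^{1-\theta'}$ once $M$ is large enough in terms of $j,\theta'$. Every object below has bounded derivatives up to an order tending to infinity with $M$. By \eqref{interp} it therefore suffices to check the case $j=0$, in $L^2$ on balls of fixed radius. In particular $E=\XX U-h$ is small.

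Let $\lambda'=\lambda+n\kappa$ and $\psi=e^{-\lambda'r}$. Fix an integer $m=\tau\geq3$ with $\tau\geq4(1+e^2)C_n\lambda'^2$. Volume comparison gives $\psi\in L^2$, so for $M>\tau$ a cutoff argument extends Theorem \ref{carleman} to $W=\psi U$. For $l\geq m+1$ we have
$$
(\XX W)_l=\psi E_l+\big((\XX\psi)(U_{l-1}+U_{l+1})\big)_l,\qquad|\XX\psi|\leq\lambda'\psi,\qquad l^{2\tau}\leq e^2(l-1)^{2\tau}.
$$
By the choice of $\tau$, the terms containing $\XX\psi$ are absorbed by the left hand side. Hence
$$
\sum_{l\geq m}\|\psi U_l\|^2_{L^2}\leq C\sum_ll^{2\tau}\|\psi E_l\|^2_{L^2}\leq C\int_X\psi^2\varphi^{2-2\theta'}\leq C\varphi(x_0)^{2-2\theta'}.
$$
Since $x_0$ is arbitrary, $\sum_{l\geq m}U_l$, $U_m$ and $U_{m+1}$ are small. For $l\geq2$ we have $\XX_+U_l=E_{l+1}-\XX_-U_{l+2}$. The weights $\varphi^{1-\theta'}$ are $\lambda$-admissible, so Lemma \ref{ckt} shows successively that $U_{m-1},\dots,U_2$ are small. \epf

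We can now carry out the first step. Here and below $b$ is any Busemann function of $X$, with any additive normalization.

\begin{prop}\label{decay}
For every $\lambda\geq1$ there is an $\epsilon(\lambda)>0$ such that if $\delta\leq\epsilon(\lambda)$ on $\{b\geq0\}$, then $\delta\leq e^{-\lambda b}$ on $X$.
\end{prop}

\pf For $a>0$ let $\varphi_a=\max(a,e^{-\lambda b})$. Mollify the function $s\mapsto\min(\lambda s,-\log a)$ at scale $C\lambda$ and compose it with the convex function $b$. This shows that, for $0<\beta\leq2$, the function $\varphi_a^\beta$ is within a factor $C(\lambda)$ of a $2\lambda$-admissible weight.

Suppose $\delta\leq\varphi_a$. The quantities estimated in this proof are all bounded, so exponents of $\varphi_a$ may be lowered freely. For a large $M$, Proposition \ref{smooth} gives $U$, bounded in $C^M$, with $|U-u|\leq C\varphi_a^{1.9}$. By \eqref{mu} we also have $\mu^2\leq C\varphi_a^{1.9}$. By Lemma \ref{lin}(1), the integral of $\XX U-h$ over any orbit segment of length at most $1$ is $O(\varphi_a^{1.9})$. Applying \eqref{interp} to this integral, as a function of the endpoint, gives $|\XX U-h|\leq C\varphi_a^{1.8}$.

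Theorem \ref{liouville} now gives $|U-U_0-U_1|\leq C\varphi_a^{3/2}$, and Lemma \ref{lin}(2) gives $|U_0|\leq C\varphi_a^{1.9}$. From Lemma \ref{lin}(3) with $\omega=U_1$ we conclude that
$$
\delta\leq C_1\varphi_a^{3/2},
$$
where $C_1$ depends on $\lambda$ but not on $a$.

Let $\epsilon=(2C_1)^{-2}$ and $a\leq\epsilon$. Where $\varphi_a=a$ we have obtained $\delta\leq a/2$, and elsewhere $\delta\leq\varphi_a=e^{-\lambda b}$. Thus $\delta\leq\varphi_a$ implies $\delta\leq\varphi_{a/2}$. The hypothesis gives $\delta\leq\varphi_\epsilon$, and the result follows by iteration. \epf

\section{The ray transform with a convex weight}

In this section the assumption $n\geq3$ is essential. For large $\lambda$ we introduce the metric
$$
g_\lambda=\lambda(g-db^2)+\lambda^2db^2,
$$
with norm $|\cdot|_\lambda$ and unit spheres $\Sigma_x\subset T_xX$. For vectors, $\lambda^{1/2}|v|\leq|v|_\lambda\leq\lambda|v|$. Geodesics, $\exp$ and $\nabla$ always refer to $g$. For $v\in\Sigma_x$ let $v_n=\lambda\,db(v)$, and let $\gamma_v$ be the geodesic with initial velocity $v$. Then
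\begin{equation}\label{escape}
\lambda\big(b(\gamma_v(t))-b(x)\big)\geq t/2-C\qquad\text{for }t\geq0,\ v_n\geq-\tfrac12.
\end{equation}
Indeed $q=\lambda\,b\circ\gamma_v$ is convex, with $q'(0)=v_n$. If $|v_n|\leq\frac12$, then $\lambda|v|^2\geq\frac34$, so $q''\geq\lambda|v|^2-q'^2/\lambda\geq\frac12$ as long as $|q'|\leq\frac12$.

For an arbitrary symmetric $2$-tensor $h$ put
$$
Jh(x,v)=\int_0^\infty h(\dot\gamma_v(t))\,dt,\qquad Ih(x,v)=Jh(x,v)+Jh(x,-v).
$$
Fix an even function $a_0\in C_c^\infty(-\frac12,\frac12)$ with $a_0\geq0$ and $a_0(0)>0$, and a nonzero $a_1\in C_c^\infty(\frac12,1)$ with $a_1\geq0$. For an even integer $m\geq2$ define
$$
\NN h(x)=\int_{\Sigma_x}a_0(v_n)\,Ih(x,v)\,v^{\otimes m}\,dv.
$$
Let $\PP h(x)$ be the covector $\omega$ minimizing $\int_{\Sigma_x}a_1(v_n)|\omega(v)+Jh(x,v)|^2dv$. Let $D$ be the symmetrized covariant derivative, so that $\frac d{dt}\omega(\dot\gamma)=D\omega(\dot\gamma)$ along geodesics. On compactly supported $1$-forms we then have
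\begin{equation}\label{gauge}
\NN D=0,\qquad\PP D=\mathrm{id}.
\end{equation}

We use weights $G=\lambda\Gamma(b)-n\kappa r$, where $\Gamma$ is a smooth function with $\frac12\leq\Gamma'\leq2$ and with fixed bounds on its higher derivatives. Put $\|T\|_0=\|e^GT\|_{L^2(g_\lambda)}$ and $\|T\|_1=\|T\|_0+\|\nabla T\|_0$.

\begin{theorem}\label{ray}
There are $m$ and $C$ such that, for all sufficiently large $\lambda$, all $G$ as above, and all $h$ with $\|h\|_0<\infty$,
$$
\|h-D\PP h\|_0\leq C\|\NN h\|_1.
$$
\end{theorem}

\pf We shall show that $\AAA=(\NN,\PP)$ is bounded from $\|\cdot\|_0$ to $\|\cdot\|_1$, and that
\begin{equation}\label{elliptic}
\|h\|_0\leq C\|\AAA h\|_1.
\end{equation}
Then \eqref{gauge} extends by density to forms with $\|\omega\|_1<\infty$. So $\AAA(h-D\PP h)=(\NN h,0)$, and the theorem follows.

We have $\AAA h(x)=\int_{\Sigma_x}A(v)Jh(x,v)\,dv$. In $g_\lambda$-orthonormal frames whose last vector is $\lambda^{-1}\nabla b$, the tensor valued function $A$ is a fixed smooth function, supported in $\{v_n\geq-\frac12\}$. Putting $w=tv$, $y=\exp_xw$ and $\hat w=\dot\gamma_w(1)$, we get
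\begin{equation}\label{kernel}
\AAA h(x)=\int_XA(w/|w|_\lambda)\,|w|_\lambda^{-n-1}\,h_y(\hat w)\,j(x,y)\,dy.
\end{equation}
Here $dy$ is the volume of $g_\lambda$, a constant multiple of that of $g$, and $dw=j\,dy$ with $j=d(x,y)^{n-1}/\JJ_x(y)$ symmetric. We split $\AAA=\AAA_R+\AAA^R$ by a smooth cutoff in $|w|_\lambda/R$, so that $|w|_\lambda\leq2R$ in the first term and $|w|_\lambda\geq R\geq 1$ in the second.

\medskip

\noindent{\it The far part.} Fix $y$ and move $x$ in a direction $V\in\Sigma_x$. The Jacobi equation gives, in the norm of $g$,
$$
\nabla_Vw=-V+O(|w||V|),\qquad\nabla_V\hat w=-V^\parallel+O(|w||V|),
$$
where $V^\parallel$ is the parallel transport of $V$ to $y$. Transporting a vector $V'$ from $x$ to $y$ changes $db(V')$ by $O(|w||V'|)$. Since $\lambda|w||V|\leq|w|_\lambda$, it follows that for $|w|_\lambda\geq1$,
$$
|\nabla_Vw|_\lambda+|\nabla_V\hat w|_\lambda\leq C|w|_\lambda,\qquad|\hat w|_\lambda\leq C|w|_\lambda^2.
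$$
By Lemma \ref{tame}, $V\log j$ is bounded, and so are $\nabla_V(\lambda\,db)$ and $\nabla_Vg_\lambda$ in the norm $|\cdot|_\lambda$. Thus the kernel of $\AAA^R$ and its derivative in $x$ are bounded by $C|w|_\lambda^Cj$. On their support \eqref{escape} gives $G(y)-G(x)\geq|w|_\lambda/8-C$ for large $\lambda$. After conjugation by $e^G$ both are therefore bounded by $Ce^{-R/20}e^{-|w|_\lambda/20}j$. Now $j\,dy=dw$ for fixed $x$, and $j\,dx=d\hat w$ for fixed $y$, while $|w|_\lambda\geq c|\hat w|_\lambda^{1/2}$. Schur's test gives
\begin{equation}\label{far}
\|\AAA^Rh\|_1\leq Ce^{-R/20}\|h\|_0.
\end{equation}

\noindent{\it The model operator.} At $p\in X$ take normal coordinates $(x',x_n)$ with $\partial_n=\nabla b$ at $p$, and use the chart $z'=\lambda^{1/2}x'$, $z_n=\lambda(b-b(p))$. Let $\alpha$ be the restriction of $\nabla^2b(p)$ to $\ker db$, and let $\beta=\Gamma'(b(p))$. These parameters lie in the compact set $1\leq\alpha\leq C$, $\frac12\leq\beta\leq2$. As $\lambda\to\infty$, the metric $g_\lambda$ tends to the Euclidean metric, $G-G(p)-\beta z_n$ tends to $0$, and the geodesic equation tends to
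\begin{equation}\label{model}
\ddot z'=0,\qquad\ddot z_n=\alpha(\dot z',\dot z').
\end{equation}
The convergence is smooth on compact sets, and uniform in $p$ and $X$. Indeed the rescaling multiplies each Christoffel symbol by a negative power of $\lambda$, except for those appearing in \eqref{model}.

Define $J,I,D,\NN,\PP$ on $\R^n$ by means of the curves \eqref{model}, and let $\AAA^0=e^{\beta z_n}(\NN,\PP)e^{-\beta z_n}$. This is a convolution operator. Its kernel is given by \eqref{kernel} multiplied by $e^{-\beta y_n}$, with
$$
x=0,\qquad j=1,\qquad y=w+\tfrac12\alpha(w',w')e_n,\qquad\hat w=w+\alpha(w',w')e_n.
$$
Since $y_n\geq|w|/2-C$ on its support, the kernel and its derivatives decrease rapidly at infinity. Near $0$ it is the sum of a term homogeneous of degree $1-n$ and a remainder whose $k$-th derivatives are $O(|y|^{2-n-k})$. Let $\sigma(\zeta)$ be the symbol of $\AAA^0$. It follows that $(1+|\zeta|)\sigma(\zeta)$ extends continuously to the radial compactification of $\R^n$, jointly in $(\alpha,\beta,\zeta)$.

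We claim that at no point of this compact parameter space does a nonzero complex tensor $H$ lie in the kernel for every $m$. Put $\tilde\zeta=\zeta+i\beta e_n$, so that $\sigma(\zeta)H=(\NN,\PP)(He^{i\tilde\zeta\cdot z})(0)$. For a constant covector $\omega$ we have $D(\omega e^{i\tilde\zeta\cdot z})=H_\omega e^{i\tilde\zeta\cdot z}$, where
\begin{equation}\label{pot}
H_\omega(v)=i(\tilde\zeta\cdot v)\,\omega(v)+\omega_n\alpha(v',v'),\qquad\sigma(\zeta)H_\omega=(0,\omega).
\end{equation}

First let $\zeta$ be finite, and let $H$ lie in all the kernels. The function $a_0(v_n)I(He^{i\tilde\zeta\cdot z})(0,v)$ is even and all its even moments vanish, so it is zero. Since $\tilde\zeta_n\neq0$, we can write $H=H'+H_\omega$ with $H'(e_n,\cdot)=0$. For unit $v$ with $v_n$ near $0$ we then have
$$
0=H'(v')\int_\R\exp\big(it\,\tilde\zeta\cdot v+\tfrac i2\tilde\zeta_n\alpha(v',v')t^2\big)\,dt.
$$
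The Gaussian integral converges and is nonzero. Hence $H'=0$, and then $\omega=0$ by \eqref{pot}.

At the point at infinity in a direction $\vartheta$, the first component of the extended symbol applied to $H$ is
$$
2\pi\int_{|v|=1,\ v\perp\vartheta}a_0(v_n)H(v)\,v^{\otimes m}\,dv.
$$
If this vanishes, contraction with $\bar H$ and the metric gives $\int a_0(v_n)|H(v)|^2dv=0$. Because $n\geq3$, there is a unit vector orthogonal to both $\vartheta$ and $e_n$. So $H$ vanishes on an open subset of $\vartheta^\perp$, and therefore $H(v)=i(\vartheta\cdot v)\omega(v)$ for some $\omega$. Passing to the limit in \eqref{pot} shows that the second component is $\omega$. This proves the claim.

The kernels decrease as $m$ increases, since $v^{\otimes m}$ is a contraction of $v^{\otimes(m+2)}$. By compactness they are all trivial for one value of $m$, which we fix. Then $|\sigma(\zeta)H|\geq c(1+|\zeta|)^{-1}|H|$. By Plancherel's theorem and the rapid decrease of the kernel, the truncated model operator satisfies
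\begin{equation}\label{modelest}
\|h\|_{L^2}\leq C\|\AAA^0_Rh\|_{H^1}
\end{equation}
for all large $R$, with $C$ independent of $R,\alpha,\beta$.

\medskip

\noindent{\it The near part.} We choose $R$ large, then $L$ large in terms of $R$, then $\lambda$ large in terms of both. Let $\BB=e^G\AAA_Re^{-G}$. In one of the above charts write $\BB\tilde h(z)=\int k(z,y)\tilde h(z+y)\,dy$. For $|z|\leq3L$ the kernel is supported in $|y|\leq CR^2$. The function $|y|^{n-1}k$ is smooth in $(z,|y|,y/|y|)$ up to $|y|=0$, and its difference from the corresponding function for $\AAA_R^0$ tends smoothly to $0$ as $\lambda\to\infty$. Hence
$$
|\partial_z^\gamma\partial_y^{\gamma'}k|\leq C_{R,\gamma,\gamma'}|y|^{1-n-|\gamma'|},
$$
and the kernel of $\BB-\AAA_R^0$ satisfies the same bounds with constants $o(1)$. Such kernels define pseudodifferential operators of order $-1$, whose norms $L^2\to H^1$ are controlled by finitely many of these constants. So on tensors supported in $|z|\leq2L$, the operator $\BB$ is bounded $L^2\to H^1$ and satisfies \eqref{modelest} with twice the constant.

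The metric $g_\lambda$ is nearly Euclidean on balls of radius $10L$. We can therefore choose functions $\chi_i$ with $\sum\chi_i^2=1$ and $|d\chi_i|_\lambda\leq C/L$, supported in $g_\lambda$-balls of radius $L$ whose doubles have bounded overlap. The kernel of $[\BB,\chi_i]$ and its gradient are bounded by $C_RL^{-1}|y|^{1-n}$. Summing over $i$, we obtain for $\tilde h=e^Gh$
$$
\|h\|_0^2=\sum_i\|\chi_i\tilde h\|_{L^2}^2\leq C\sum_i\|\BB\chi_i\tilde h\|^2_{H^1}\leq C\|\AAA_Rh\|_1^2+C_RL^{-2}\|h\|_0^2,
$$
with $C$ independent of $R$ and $L$. The same partition shows that $\AAA_R$ is bounded. Together with \eqref{far}, this proves the boundedness of $\AAA$ and \eqref{elliptic}. \epf

We now return to the tensor $h$ of section 3 and carry out the second step.

\begin{prop}\label{boost}
There are constants $\lambda_0\geq2$ and $C_2$ such that if $\lambda\geq\lambda_0$ and $\delta\leq e^{-\lambda b}$ on $X$, then $\delta\leq\lambda^{C_2}e^{-3\lambda b/2}$ on $X$.
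\end{prop}

\pf Let $\varphi=e^{-\lambda b}$. We write $T\preceq\varphi^\beta$ if $|T|\leq\lambda^C\varphi^\beta$ on $X$, with $C$ independent of $\lambda$. It makes no difference whether $g$ or $g_\lambda$ is used here, and for bounded $T$ the exponent may be lowered. Fix $M$ large enough for the two interpolations involving $\NN h$ and $\PP h$ below. By \eqref{mu}, Lemma \ref{lin}(1) and \eqref{interp},
$$
\mu\preceq\varphi^{0.95},\qquad\XX u-h\preceq\varphi^{1.9},\qquad\nabla^jh\preceq\varphi^{0.9}\quad(j\leq M).
$$
For $v\in\Sigma_x$, the derivatives of $\dot\gamma_v(t)$ in $(x,v)$ up to order $M$ are bounded by $\lambda^C(1+t)^C\exp(C\lambda^{-1/2}t)$. On the other hand \eqref{escape} gives $\varphi(\gamma_v(t))\leq Ce^{-t/2}\varphi(x)$ when $v_n\geq-\frac12$. For large $\lambda$ we may thus differentiate under the integral sign, and we obtain
\begin{equation}\label{apriori}
\nabla^j\NN h,\ \nabla^j\PP h\preceq\varphi^{0.9}\qquad(j\leq M).
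\end{equation}

If $|v_n|\leq\frac12$, then $u$ tends to $0$ at both ends of $\gamma_v$, so $\XX u$ has integral zero along it. Hence $\NN h\preceq\varphi^{1.9}$. Using \eqref{apriori} and \eqref{interp} on balls of radius $1/\lambda$, we get $\NN h,\nabla\NN h\preceq\varphi^{1.8}$.

Take $\Gamma$ concave, with $\Gamma(s)=1.8s$ for $s\leq s_0$ and $\Gamma'=\frac12$ for $s\geq s_0+1$. Then $\|h\|_0<\infty$, and $\|\NN h\|_1\leq\lambda^C$ uniformly in $s_0$ and in the centre $x_0$ of $r$. Put $\omega=\PP h$. Applying Theorem \ref{ray} and letting $s_0\to\infty$ gives
$$
\|h-D\omega\|_{L^2(B(x_0,1/\lambda))}\leq\lambda^C\varphi(x_0)^{1.8}
$$
for every $x_0$. By \eqref{apriori} and \eqref{interp} again, $h-D\omega\preceq\varphi^{1.7}$, and so $\XX(u-\omega)\preceq\varphi^{1.7}$.

Let $v$ be a unit vector with $db(v)\geq0$. Then $u-\omega$ tends to $0$ along the ray in the direction $v$. Integrating along this ray and using \eqref{escape} gives $u(x,v)-\omega(v)\preceq\varphi^{1.7}$. By Lemma \ref{lin}(2) the same holds for $-v$. Lemma \ref{lin}(3) now gives $\delta\preceq\varphi^{1.7}$, and hence $\delta\preceq\varphi^{3/2}$. \epf

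\section{Proofs of theorems}

\subsection{Vanishing of the defect}\mbox{}

\noindent{\bf Proof of Theorem \ref{main}:} Suppose $\lambda\geq\lambda_0$ and $\delta\leq e^{-\lambda b}$. By Proposition \ref{boost}, the same inequality holds with $\lambda$ replaced by $3\lambda/2$ and $b$ by $b-C_2\lambda^{-1}\log\lambda$. We iterate this. The shifts of $b$ have sum at most $C_3\lambda^{-1}\log\lambda$, while the exponents tend to infinity. Thus for $\lambda\geq\lambda_0$,
\begin{equation}\label{vanish}
\delta\leq e^{-\lambda b}\text{ on }X\quad\Longrightarrow\quad\delta=0\text{ on }\{b\geq C_3\lambda^{-1}\log\lambda\}.
\end{equation}
Let $\epsilon=\epsilon(\lambda_0)$ be given by Proposition \ref{decay}. That proposition and \eqref{vanish} show that $\delta$ vanishes outside some horoball.

It remains to shrink this horoball. Suppose $\delta=0$ on $\{b\geq0\}$. The tame functions $u_\xi$ vanish there by Lemma \ref{map}, so Taylor's formula along the gradient lines of $b$ gives $\delta\leq C_N|b|^N$ for every $N$. Fix $N>2C_3$, and then fix $\lambda\geq\lambda_0$ so large that $s=2C_3\lambda^{-1}\log\lambda$ satisfies
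$$
C_Ns^N\leq\lambda^{-2C_3}=e^{-\lambda s}.
$$
Then $\delta\leq e^{-\lambda(b+s)}$ on $\{-s\leq b\leq0\}$. This inequality also holds on $\{b\leq-s\}$, since $\delta\leq1$, and on $\{b\geq0\}$. By \eqref{vanish} applied to $b+s$, the defect vanishes on $\{b\geq-s/2\}$. The number $s$ depends only on $n$ and $\Lambda$, so repeating the argument gives $\delta\equiv0$. \epf

In what follows we use a consequence of \eqref{gmvt}. If $\ell=\log(\rho_y/\rho_x)$, then for distinct $\xi,\eta,\eta'$,
\begin{equation}\label{three}
u(x,y,\xi)=\ell(\xi,\eta)+\ell(\xi,\eta')-\ell(\eta,\eta').
\end{equation}
Given $\xi$, we can take the three directions at mutual angles $2\pi/3$ at $x$, and then the three $\rho_x$-distances are at least $\sqrt3/2$.

\medskip

\noindent{\bf Proof of Theorem \ref{sparse}:} Otherwise there are counterexamples $f_k:\partial X_k\to\partial Y_k$ with $R_k\to\infty$. By Theorem \ref{main} there are points $x_k$ with $\delta_k(x_k)>\epsilon$. Let $y_k=y(x_k)$. In normal coordinates at these points, a subsequence of the metrics converges smoothly on compact sets to members $X,Y$ of $\HH(n,\Lambda)$.

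Identify the boundaries with the unit spheres at the origins. The visual metrics at the origins converge uniformly, and the Busemann functions vanishing at the origins converge locally uniformly. Indeed, on a fixed compact set both are determined up to $O(e^{-T})$ by the distances in the ball of radius $T$. By \eqref{gmvt} and \eqref{angle} the maps $f_k^{\pm1}$ are equicontinuous, so a subsequence converges to a Moebius homeomorphism $f$. By \eqref{three} the functions $u_k(x_k,y_k,\cdot)$ converge uniformly, so $\delta_k\to\delta$ locally uniformly. Thus $\delta\geq\epsilon$ at the origin and $\delta\leq\epsilon$ outside the ball of radius $2D$. This contradicts Theorem \ref{main}. \epf

\subsection{Deformations}

In a CAT($-1$) space the function $\rho_x(p,q)=e^{-(p|q)_x}$ satisfies the triangle inequality for interior points as well \cite{NS}. Hence, for a quasi-geodesic ray $\gamma$ ending at $\xi$ and an integer $T$,
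\begin{equation}\label{tail}
\rho_x(\gamma(T),\xi)\leq\sum_{j\geq T}\exp\big(d(\gamma(j),\gamma(j+1))-d(x,\gamma(j))\big).
\end{equation}

\noindent{\bf Proof of Theorem \ref{deform}:} Let $L$ be the bi-Lipschitz constant. Suppose $|g-g_0|_{g_0}\leq\epsilon'$ on the $g_0$-ball $B(x,2R)$, and let $10T\leq R$. For a $g_0$-ray $\gamma$ from $x$, the right hand side of \eqref{tail} is at most $Ce^{-T}$ for the metric $g_0$, and at most $Ce^{-T/2}+C_Le^{-R/L}$ for $g$. For two such rays, the values of $(\gamma_1(T)|\gamma_2(T))_x$ in the two metrics differ by at most $C\epsilon'T$. The visual metrics at $x$ therefore satisfy
$$
|\rho_{x,g}-\rho_{x,g_0}|\leq C(e^{-T/2}+\epsilon'T)+C_Le^{-R/L}.
$$
Choose $T$ large and then $\epsilon'$ small, both independently of $L$, and finally $R$ large. By \eqref{three} with $y=x$ we get $\delta(x)\leq\epsilon$. This holds outside the $2R$-neighbourhood of the given horoball, which is again a horoball, so Theorem \ref{main} applies.

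For a family $(g_t)$, subdivide $[0,1]$ so that consecutive metrics are $\epsilon'$-close. The boundary maps between them are Moebius, hence extend to isometries, and we compose these. \epf

\subsection{Nearly constant curvature at infinity}\mbox{}

\noindent{\bf Proof of Theorem \ref{pinched}:} We localize an argument of Biswas \cite{B3}. Let $y=y(x)$, and write $u=u(x,y,\cdot)$. Given $T$, it follows from \eqref{qi} that for $x$ outside a compact set the pinching hypothesis holds on both $B(x,T)$ and $B(y,T)$. Rauch comparison in these convex balls, together with \eqref{tail}, gives
\begin{equation}\label{almost}
\rho_x^a=\sin\tfrac12\angle_x+o(1),\qquad\rho_y^a=\sin\tfrac12\angle_y+o(1),
\end{equation}
uniformly as $T\to\infty$ and $\epsilon'\to0$ (note that $1\leq a\leq\kappa$).

Applying \eqref{gmvt} to pairs which are opposite at $x$, and then to pairs which are opposite at $y$, shows that $\max u=-\min u$. This holds for every point of $Y$ in place of $y$, so $y$ minimizes $\max u$, and the minimum is $\delta=\delta(x)$. Hence the vectors $w_\xi(y)$ with $u(\xi)=\delta$ do not lie in an open half-space. We can therefore find $\xi,\eta$ with $u(\xi)=u(\eta)=\delta$ and $\theta_y:=\angle_y(\xi,\eta)\geq\pi/2$. Put $\theta_x=\angle_x(\xi,\eta)$.

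Let $\bar\eta$ be opposite to $\eta$ at $x$. Then $0\leq u(\eta)+u(\bar\eta)=2\log\rho_y(\eta,\bar\eta)\leq0$. So $u(\bar\eta)=-\delta$, and $\bar\eta$ is opposite to $\eta$ at $y$ as well. By \eqref{gmvt},
$$
\rho_y(\xi,\bar\eta)=\rho_x(\xi,\bar\eta),\qquad\rho_y(\xi,\eta)=e^\delta\rho_x(\xi,\eta).
$$
By \eqref{almost} the first equality gives $\cos\frac12\theta_x=\cos\frac12\theta_y+o(1)$. Since $\theta_y\geq\pi/2$, the second then gives $e^{a\delta}=1+o(1)$. For suitable $T$ and $\epsilon'$ we thus have $\delta\leq\epsilon$ outside a compact set, and Theorem \ref{main} applies. \epf

\noindent{\bf Proof of Corollary \ref{ah}:} Both metrics are bi-Lipschitz to the Poincar\'e metric, so their boundaries at infinity are the boundary of the ball. Their curvatures tend to $-1$, and all derivatives of their curvature tensors are bounded. After multiplication by a common constant they satisfy the hypotheses of Theorem \ref{pinched}, for some $\Lambda$ and $a$. Twice the logarithm of a cross-ratio is an alternating sum of four renormalized distances, since the terms $\log\varrho$ cancel. The identity of the boundary is therefore Moebius. \epf

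\noindent{\bf Proof of Corollary \ref{mls}:} Equality of the marked length spectra implies that the equivariant boundary map between the universal covers is Moebius (\cite{O}; see also \cite[section 5]{B1}). It extends to an isometry by Theorem \ref{deform} or Theorem \ref{pinched}. An isometry is determined by its boundary values, so the extension is equivariant and descends to the quotient. \epf

\end{document}
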